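\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The $C^{p'}$-regularity conjecture]{The $C^{p'}$-regularity conjecture for large $p$ in all dimensions at once}
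\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is an absolute constant $p_0$ such that, for every $p\ge p_0$ and every dimension, solutions of $\Delta_pu\in L^\infty$ have the optimal regularity $C^{1,1/(p-1)}$, in the interior and up to the boundary. The same holds for $p$ in an absolute right neighborhood of $2$. For these $p$, the optimal H\"older gradient estimate for the parabolic $p$-Laplace equation follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the optimal regularity of weak solutions of the degenerate $p$-Laplace equation
\begin{equation}\label{e1.1}
\left\{\begin{aligned}
-\Delta_pu&=f&&\text{in }\Omega\\
u&=g&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, $f$ is bounded and $\Delta_pu\coloneqq\dv(|Du|^{p-2}Du)$. Our standing assumptions are
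\[
2<p<\infty\quad\text{and}\quad n\ge2 .
\]

The gradient of a solution is locally H\"older continuous by the work of Ural'tseva \cite{Ura}, Uhlenbeck \cite{Uhl}, DiBenedetto \cite{DiB} and Tolksdorf \cite{Tol}, and Lieberman \cite{Lie} carried this estimate to the boundary. For parabolic equations, interior estimates are due to DiBenedetto and Friedman \cite{DF} and to Imbert, Jin and Silvestre \cite{IJS}. Lee, Lian, Yun and Zhang \cite{LLYZ2} proved pointwise boundary estimates and global estimates. In all these results the admissible exponents are limited by a small unspecified number, which comes from the homogeneous equation.

Let $p'=p/(p-1)$. Since $\Delta_p|x|^{p'}$ is constant, the gradient exponent for \eqref{e1.1} cannot exceed $1/(p-1)$. The \emph{$C^{p'}$-regularity conjecture} asserts that this value is attained. By \cite{LLYZ1}, the conjecture also decides the optimal regularity for $u_t=\Delta_pu$. Ara\'ujo, Teixeira and Urbano proved it in the plane \cite{ATU1}, where complex analytic tools are available (see also \cite{IM}), and for special classes of solutions in higher dimensions \cite{ATU2}. Oh \cite{Oh} proved it for axially symmetric solutions.

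Two recent works treat general solutions and are the closest to ours. In any given dimension, Lee and Lee \cite{LL} proved the conjecture for $p$ sufficiently close to $2$, and Ma, Wang and Zhu \cite{MWZ} proved it for $p$ sufficiently large, by means of a rigidity theorem for entire solutions. We are not aware of a bound on the latter threshold that is independent of $n$. Without such a bound, there is no large exponent $p$ for which the conjecture is known in all dimensions.

Our aim is to prove the conjecture on a half-line of exponents in all dimensions simultaneously. A constant is called \emph{absolute} if it depends on no parameter, and in particular not on $n$.

\begin{theorem}\label{th1.1}
There are absolute constants $2<p_1<p_0<\infty$ with the following property. Let $n\ge2$ be arbitrary and suppose that
\begin{equation}\label{e1.2}
p\in(2,p_1]\cup[p_0,\infty).
\end{equation}
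Let $u\in W^{1,p}(B_1)\cap L^\infty(B_1)$ be a weak solution of $-\Delta_pu=f$ in $B_1$ with $f\in L^\infty(B_1)$. Then $u\in C^{1,\frac1{p-1}}(\overline{B_{1/2}})$ and
\[
\|u\|_{C^{1,\frac1{p-1}}(\overline{B_{1/2}})}\le C\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big),
\]
where $C$ depends only on $n$ and $p$.
\end{theorem}

\begin{remark}
We do not settle the whole conjecture. Nothing is proved here for $p$ in the fixed interval $(p_1,p_0)$, and we do not compute $p_0$. The main contribution is the range $p\ge p_0$. For $p$ near $2$ the result is essentially that of \cite{LL}; we include a short proof in which the interval is visibly independent of $n$.
\end{remark}

\begin{remark}
Where $Du\neq0$, the homogeneous equation reads
\[
\frac{D^2u\,Du\cdot Du}{|Du|^2}+\frac{\Delta u}{p-2}=0 .
\]
For fixed $n$, it tends to the infinity Laplace equation as $p\to\infty$, and $C^{1,\alpha}$ estimates for the limit have recently been obtained in \cite{OAI}. If $n$ is comparable to $p$ or larger, the second term is not negligible. For example, the radial solution $|x|^{(p-n)/(p-1)}$ is then far from a cone. Accordingly, our proof makes no use of the infinity Laplacian.
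\end{remark}

The optimal exponent persists up to the boundary.

\begin{theorem}\label{th1.2}
Suppose that \eqref{e1.2} holds and that $\partial\Omega$ is smooth. Let $u\in W^{1,p}(\Omega)$ be the weak solution of \eqref{e1.1} with $f\in L^\infty(\Omega)$ and $g\in C^{1,\frac1{p-1}}(\overline\Omega)$. Then
\[
\|u\|_{C^{1,\frac1{p-1}}(\overline\Omega)}\le C\Big(\|g\|_{C^{1,\frac1{p-1}}(\overline\Omega)}+\|f\|_{L^\infty(\Omega)}^{\frac1{p-1}}\Big),
\]
where $C$ depends only on $n$, $p$ and $\Omega$.
\end{theorem}

By \cite[Theorem 1.2]{LLYZ1}, if solutions of $\Delta_pu\in L^\infty$ are locally $C^{1,\alpha}$ with $\alpha\le1/(p-1)$, then the gradient of a solution of $u_t=\Delta_pu$ is H\"older continuous with exponent $\alpha$ in $x$ and $\alpha/(1+\alpha)$ in $t$. Hence Theorem \ref{th1.1} gives the following.

\begin{corollary}\label{co1.1}
Suppose that \eqref{e1.2} holds and let $u$ be a bounded viscosity solution of $u_t=\Delta_pu$ in $Q_1$. Then
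\[
|Du(x,t)-Du(y,s)|\le C\big(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\big)\quad\text{for all }(x,t),(y,s)\in Q_{1/2},
\]
where $C$ depends only on $n$, $p$ and $\|u\|_{L^\infty(Q_1)}$.
\end{corollary}

These results rest on a Liouville theorem.

\begin{definition}
We call $(p,\alpha)$ a \emph{Liouville pair} if, for every $n$, every $p$-harmonic function $u$ in $\R^n$ with
\begin{equation}\label{e1.3}
\sup_{x\in\R^n}(1+|x|)^{-\alpha}|Du(x)|<\infty
\end{equation}
is affine.
\end{definition}

\begin{theorem}\label{th1.3}
For every $K\ge1$ there is $p(K)$, depending only on $K$, such that $(p,K/(p-1))$ is a Liouville pair for all $p\ge p(K)$.
\end{theorem}

\begin{corollary}\label{co1.2}
Let $\alpha(n,p)$ be the supremum of the $\alpha\in(0,1)$ for which all $p$-harmonic functions of $n$ variables are locally $C^{1,\alpha}$. Then
\[
\lim_{p\to\infty}\,(p-1)\inf_{n\ge2}\alpha(n,p)=\infty .
\]
\end{corollary}

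We now comment on the proof of Theorem \ref{th1.3}. We study the direction field $\nu=Du/|Du|$ along the diffusion generated by the linearized equation. The use of this diffusion is the probabilistic form of the adjoint method of Evans and Smart \cite{ES}. The other tools are classical: Doob's transform, Girsanov's theorem with a drift that steers Brownian motion to a prescribed endpoint (in the spirit of F\"ollmer \cite{Fol}), and the Gaussian spectral gap. None of them involves the dimension. They are combined as follows.

\begin{enumerate}[label=(\roman*)]
\item (A diffusion for pairs of points; Section \ref{S2}) If $u$ is not affine, we construct a pair of particles at which $\nu$ never takes the same value. By \eqref{e1.3}, on a typical dyadic time interval each of the two directions moves by $O(p^{-1/2})$ times their mutual distance (Lemma \ref{le2.2}).

\item (Comparison with the Gaussian measure; Section \ref{S3}) Each particle is a Brownian motion, plus a large displacement along $\nu$, plus a remainder. At the times when the large displacement vanishes, the remainder can be written as the integral of a drift with bounded energy. At these times the particles avoid sets of small Gaussian measure (Lemma \ref{le3.2}).

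\item (Liouville theorem when $p\gg2$; Section \ref{S4}) The spectral gap now forces $\nu$ to lie, with high probability, in a bounded number of caps of radius $O(p^{-1/2})$ (Lemma \ref{le4.1}). Since $\nu$ is almost a martingale, it must then be almost at rest (Lemma \ref{le4.2}). The drift in (ii) therefore tends to zero, and the particles become independent Gaussians. A second use of the spectral gap contradicts (i).

\item (Liouville theorem when $p-2\ll1$; Section \ref{S5}) Here a differential inequality for the Gaussian variance of $Du$ is enough.

\item (Interior and global regularity; Section \ref{S6}) We pass from the Liouville theorems to the estimates by Simon's blow-up method \cite{Sim}. The principle that an exponent above $1/(p-1)$ for the homogeneous equation implies the conjecture is due to \cite{ATU1,ATU2}.
\end{enumerate}

Two lemmas on Brownian motion are proved in Appendix \ref{SA}.

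\begin{notation}
We use the following conventions.
\begin{enumerate}
\item $B_r$ is the open ball of radius $r$ centered at $0$, $B_r^+=B_r\cap\{x_n>0\}$ and $Q_r=B_r\times(-r^2,0]$.
\item $|M|$ is the Frobenius norm of a matrix $M$. For a vector field $\phi$, we write $D\phi=(\partial_j\phi_i)$.
\item Absolute constants and constants with indicated dependence, such as $C(K,l)$, never depend on $n$ or $p$ unless these are listed.
\end{enumerate}
\end{notation}

\section{A diffusion for pairs of points}\label{S2}
In this section we write $m\coloneqq p-2$ and assume that $m\ge2$. We fix a non-affine $p$-harmonic function $u$ in $\R^n$ satisfying \eqref{e1.3} with $\alpha=K/(p-1)\le K/m$. The symbol $C_u$ denotes constants that may depend on $u$, $n$, $p$, $K$ and the starting point of the diffusion, but not on time. They will disappear when we pass to a large scale in Lemma \ref{le2.4}.

The function $u$ is $C^1$ in $\R^n$ and smooth in $\{Du\ne0\}$. On this set define
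\[
\nu=\frac{Du}{|Du|},\quad v=\sqrt m\,\nu,\quad A=I+v\otimes v,\quad \cL\phi=\tr(AD^2\phi)+2(Dv\,v)\cdot D\phi .
\]
For a scalar or vector valued $\phi$, put $|D\phi|_A^2=|D\phi|^2+|D\phi\,v|^2$, and let $\omega=|D\nu|_A^2$.

Differentiating $\tr(AD^2u)=0$ and using $D\nu=(I-\nu\otimes\nu)D^2u/|Du|$, we get $\cL(Du)=0$. Expand $\cL(|Du|\nu)=0$ and use $\nu^TD\nu=0$ and $\nu\cdot\cL\nu=-\omega$. This gives the Bochner identities
\begin{equation}\label{e2.1}
\cL|Du|=\omega|Du|\quad\text{and}\quad \cL\nu+2D\nu\,A\,D\log|Du|=-\omega\nu .
\end{equation}

We now work with pairs $(x^1,x^2)\in\R^{2n}$. A superscript $i\in\{1,2\}$ means evaluation at $x^i$, or action on the variable $x^i$. Let
\[
J=|Du(x^1)||Du(x^2)|-Du(x^1)\cdot Du(x^2)\quad\text{and}\quad \mathcal D=\{J>0\}.
\]
The open set $\mathcal D$ is not empty. Otherwise $\nu$ would be constant, so that $u$ would be a $p$-harmonic function of one variable, and hence affine. In $\mathcal D$ we have
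\[
J=\tfrac12|Du(x^1)||Du(x^2)|\,\delta^2,\quad\text{where }\delta\coloneqq|\nu^1-\nu^2|\in(0,2].
\]
With $h^i=D_{x^i}\log J$, define
\[
\cG=\sum_{i=1}^2\big(\cL^i+2A^ih^i\cdot D_{x^i}\big)\quad\text{and}\quad
\cE=\sum_{i=1}^2\Big(\frac{2\omega^i}{\delta^2}+A^ih^i\cdot h^i\Big).
\]

\begin{lemma}\label{le2.1}
In $\mathcal D$ we have $\cG\log J=\cE$ and $\cG(1/J)\le0$. Moreover,
\[
\omega^i\le\tfrac12\delta^2\cE,\quad |\cG\nu^i|\le3\delta\cE\quad\text{and}\quad|A^ih^i|^2\le2m\cE .
\]
\end{lemma}

\begin{proof}
By $\cL(Du)=0$ and \eqref{e2.1},
\[
(\cL^1+\cL^2)J=|Du(x^1)||Du(x^2)|(\omega^1+\omega^2)=\frac{2(\omega^1+\omega^2)}{\delta^2}J .
\]
The chain rule gives $\cG\log J=\cE$ and $\cG(1/J)=J^{-1}(\sum_iA^ih^i\cdot h^i-\cE)\le0$. The first and third inequalities follow from the definition of $\cE$ and $A\le2mI$.

Since $h^i=D\log|Du|(x^i)+2D_{x^i}\delta/\delta$, the second identity in \eqref{e2.1} yields
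\[
\cG\nu^i=-\omega^i\nu^i+\frac4\delta D\nu^iA^iD_{x^i}\delta .
\]
As $|D_{x^i}\delta|_A^2\le\omega^i$ and $\delta\le2$, we obtain $|\cG\nu^i|\le6\omega^i/\delta\le3\delta\cE$.
\end{proof}

On a filtered probability space $(\PP,(\cF_t))$, let $(W^1,\beta^1,W^2,\beta^2)$ be a standard Brownian motion, with $W^i\in\R^n$ and $\beta^i\in\R$. Let $(X^1,X^2)$ be the diffusion with generator $\frac12\cG$, started at a point of $\mathcal D$. It solves
\begin{equation}\label{e2.2}
dX^i=dW^i+V^i\,d\beta^i+(\sigma^i+A^ih^i)\,dt,
\end{equation}
where
\[
V^i=v(X^i),\quad \Sigma^i=Dv(X^i)\quad\text{and}\quad \sigma^i=\Sigma^iV^i .
\]
We write $\cE_t$, $\delta_t$, $J_t$ for the values along the process. By It\^o's formula,
\begin{equation}\label{e2.3}
dV^i=\Sigma^i\,dW^i+\sigma^i\,d\beta^i+k^i\,dt
\end{equation}
with $k^i=\frac12\sqrt m\,\cG\nu^i$. Lemma \ref{le2.1} shows that $k^i$ and $q^i\coloneqq|\Sigma^i|^2+|\sigma^i|^2=m\omega^i$ satisfy
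\begin{equation}\label{e2.4}
q^i\le\tfrac12m\delta^2\cE\le2m\cE\quad\text{and}\quad|k^i|\le\tfrac32\sqrt m\,\delta\cE\le3\sqrt m\,\cE .
\end{equation}

\begin{lemma}\label{le2.2}
The process exists and stays in $\mathcal D$ for all time, and
\[
\E\int_0^tm\cE_s\,ds\le4K\log(1+t)+C_u\quad\text{for all }t>0 .
\]
\end{lemma}

\begin{proof}
The coefficients of \eqref{e2.2} are smooth in $\mathcal D$. For large $l$, let $\tau_l$ be the exit time from the compact set $\{J\ge1/l,\ |x^1|+|x^2|\le l\}\subset\mathcal D$, and put $F=\E\int_0^{t\wedge\tau_l}\cE_s\,ds<\infty$. The drift in \eqref{e2.2} is at most $\sqrt{8m\cE}$ in norm, so that
\begin{equation}\label{e2.5}
1+\E|X^i_{t\wedge\tau_l}|\le C_u\sqrt{(1+t)(1+F)} .
\end{equation}
By It\^o's formula, Lemma \ref{le2.1}, \eqref{e1.3} and Jensen's inequality,
\[
\tfrac12F=\E\log J_{t\wedge\tau_l}-\log J_0\le C_u+\alpha\log(1+t)+\alpha\log(1+F).
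\]
Since $\alpha\log(1+F)\le F/4+C_u$, we get $F\le4\alpha\log(1+t)+C_u$, uniformly in $l$.

We also have $\E[1/J_{t\wedge\tau_l}]\le1/J_0$. Together with \eqref{e2.5} and Markov's inequality, this shows that $\PP(\tau_l\le t)\to0$ as $l\to\infty$. The lemma follows by monotone convergence.
\end{proof}

The drift of $V^i$ is of order $m^{-1/2}$ per dyadic time interval. We use this to show that $V^i$ can hardly move while it lies in a ball of bounded radius to which its own law gives a definite mass. Define
\[
\Theta^i_t(z)=\E\big[(1+|z-V^i_t|^2)^{-3/2}\big]\quad\text{for }z\in\R^n .
\]

\begin{lemma}\label{le2.3}
For $i=1,2$ and all $t>0$,
\[
\sqrt m\;\E\int_0^tq^i_s\,\Theta^i_s(V^i_s)\,ds\le48K\log(1+t)+C_u .
\]
\end{lemma}

\begin{proof}
Let $\hat V$ be an independent copy of $V=V^i$. The function $\phi(z)=(1+|z|^2)^{1/2}$ satisfies $|D\phi|\le1$ and $D^2\phi\ge\phi^{-3}I$. Also $0\le\phi(V-\hat V)\le1+2\sqrt m$. By It\^o's formula and \eqref{e2.4},
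\[
\frac12\,\E\int_0^tq^i_s\,\phi(V_s-\hat V_s)^{-3}\,ds\le1+2\sqrt m+6\sqrt m\;\E\int_0^t\cE_s\,ds .
\]
Integrate out $\hat V$ on the left and apply Lemma \ref{le2.2} on the right.
\end{proof}

Next we choose a good scale. Let $w(t)=\min\{t,1/t\}^{1/4}$ and
\[
\rho(t)=\E\Big[m\cE_t+\sqrt m\sum_{i=1}^2q^i_t\,\Theta_t^i(V^i_t)\Big],\qquad
\mathcal I(\lambda)=\int_0^\infty w(t/\lambda)\rho(t)\,dt .
\]

\begin{lemma}\label{le2.4}
Let $K_1=801K$. After replacing $u$ by $u(\sqrt\lambda\,\cdot)$ and $X^i_t$ by $\lambda^{-1/2}X^i_{\lambda t}$ for a suitable $\lambda$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $|X^i_0|\le1/m$ and $\mathcal I(1)\le K_1$.
\item For every $L_0\ge2$ there is $L\in[L_0,L_0^2]$ with $\mathcal I(L)\le2K_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{le2.2} and \ref{le2.3}, $\int_0^t\rho\le100K\log(1+t)+C_u$. Hence $\mathcal I$ is finite and continuous. For $\Lambda\ge1$, Fubini's theorem gives
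\begin{align*}
\int_1^\Lambda\mathcal I(\lambda)\frac{d\lambda}\lambda
&\le8\int_0^\infty\min\{1,(\Lambda/t)^{1/4}\}\rho(t)\,dt\\
&=2\int_1^\infty s^{-5/4}\int_0^{\Lambda s}\rho(t)\,dt\,ds\le800K\log\Lambda+C_u .
\end{align*}
Thus $\Phi(\Lambda)=\int_1^\Lambda\mathcal I(\lambda)\,d\lambda/\lambda-K_1\log\Lambda$ tends to $-\infty$. Let $\lambda$ be a maximum point of $\Phi$ on $[\lambda_0,\infty)$, where $\lambda_0=1+m^2\max_i|X^i_0|^2$.

The rescaled process solves \eqref{e2.2} for the rescaled function, and the quantities $V^i$, $\cE\,dt$ and $q^i\,dt$ are invariant under the scaling. After rescaling we therefore have $|X_0^i|\le1/m$ and
\[
\int_1^\Lambda\mathcal I(s)\frac{ds}s\le K_1\log\Lambda\quad\text{for all }\Lambda\ge1 .
\]
Letting $\Lambda\downarrow1$ gives (i), and taking $\Lambda=L_0^2$ gives (ii).
\end{proof}

From $\mathcal I(1)\le K_1$, \eqref{e2.3}, \eqref{e2.4} and Doob's inequality, we obtain for every $l\ge1$
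\begin{gather}
\E\int_{1/l}^l\cE_t\,dt\le\frac{K_1l^{1/4}}m,\qquad
\E\int_{1/l}^lq^i_t\,\Theta^i_t(V^i_t)\,dt\le\frac{K_1l^{1/4}}{\sqrt m},\label{e2.6}\\
\E\sup_{1/l\le t\le l}|V^i_t-V^i_1|\le C(K,l).\label{e2.7}
\end{gather}

\section{Comparison with the Gaussian measure}\label{S3}
In this section and the next, we suppose that Theorem \ref{th1.3} is false for some $K$. Then there is a sequence $m=p-2\to\infty$ with non-affine solutions as in Section \ref{S2}, in dimensions $n=n(m)$ about which nothing is known. We normalize each of them by Lemma \ref{le2.4} and suppress the index $m$. The symbol $o(1)$ and convergence in probability refer to $m\to\infty$.

\begin{lemma}\label{le3.1}
There are a probability measure $\Q$, whose total variation distance from $\PP$ is $o(1)$, and a standard $(\Q,\cF_t)$-Brownian motion $(\tilde W^1,\tilde\beta^1,\tilde W^2,\tilde\beta^2)$ such that
\begin{equation}\label{e3.1}
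dV^i=\Sigma^i\,d\tilde W^i+\sigma^i\,d\tilde\beta^i+\tilde k^i\,dt\quad\text{with}\quad|\tilde k^i|\le5\sqrt m\,\cE .
\end{equation}
Moreover, with probability $1-o(1)$,
\begin{equation}\label{e3.2}
X^i_t=\tilde W^i_t+\tilde\beta^i_tV^i_t+Z^i_t+z^i\quad\text{for all }t\in[1,m],
\end{equation}
where $Z^i_t=-\int_0^t\tilde\beta^i_s\,dV^i_s$, and $z^i$ is $\cF_1$-measurable and tends to $0$ in probability.
\end{lemma}

\begin{proof}
Let $S=m\wedge\inf\{t\ge1/m:\int_{1/m}^t\cE_s\,ds\ge1\}$ and let $\chi$ be the indicator function of $[1/m,S]$. By \eqref{e2.6}, $\E\int_{1/m}^m\cE_t\,dt\le K_1m^{-3/4}$. In particular, $\PP(S=m)\to1$. Put
\[
\tilde W^i_t=W^i_t+\int_0^t\chi h^i\,ds\quad\text{and}\quad\tilde\beta^i_t=\beta^i_t+\int_0^t\chi\,V^i\cdot h^i\,ds .
\]
Note that $\sum_i(|h^i|^2+(V^i\cdot h^i)^2)\le\cE$. By Girsanov's theorem these processes form a Brownian motion under an equivalent measure $\Q$. The relative entropy of $\PP$ with respect to $\Q$ is at most $K_1m^{-3/4}$, and Pinsker's inequality gives the claim on the total variation.

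Equation \eqref{e3.1} holds with $\tilde k^i=k^i-\chi(\Sigma^ih^i+\sigma^i\,V^i\cdot h^i)$, and $|\tilde k^i|\le|k^i|+\sqrt{q^i\cE}\le5\sqrt m\,\cE$. Finally,
\begin{align*}
dX^i&=d\tilde W^i+V^id\tilde\beta^i+\sigma^idt+(1-\chi)A^ih^i\,dt,\\
d(\tilde\beta^iV^i)&=V^id\tilde\beta^i+\tilde\beta^idV^i+\sigma^idt .
\end{align*}
Subtracting, we obtain \eqref{e3.2} on $\{S=m\}$ with $z^i=X^i_0+\int_0^{1/m}A^ih^i\,dt$. By Lemmas \ref{le2.1} and \ref{le2.4},
\[
\E|z^i|\le\frac1m+(2K_1)^{1/2}\Big(\int_0^{1/m}t^{-1/4}\,dt\Big)^{1/2}\to0 .\qedhere
\]
\end{proof}

From now on we pass freely between $\PP$ and $\Q$ in estimates of probabilities that allow an error $o(1)$.

The term $\tilde\beta^iV^i$ in \eqref{e3.2} has size $\sqrt m$, so we observe the particles only when it vanishes. For $a>0$, let
\[
T^i_a=\inf\{t\ge a:\tilde\beta^i_t=0\},\quad
\bX_a=\big(X^1_{T^1_a},X^2_{T^2_a}\big),\quad
\bW_a=\big(\tilde W^1_{T^1_a},\tilde W^2_{T^2_a}\big).
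\]
Under $\Q$, the law of $T_a^i/a$ is a fixed probability measure on $(1,\infty)$. By the arcsine law, $\Q(T^i_1\ge s)\le s^{-1/2}$.

\begin{lemma}\label{le3.2}
Fix $L_0\ge2$ and let $L=L(m)\in[L_0,L_0^2]$ be as in Lemma \ref{le2.4}.
\begin{enumerate}[label=(\roman*)]
\item For every $\varepsilon>0$ there is $M=M(K,\varepsilon)$, independent of $L_0$, such that
\begin{equation}\label{e3.3}
\Q\big((\bX_1,\bX_L)\in E\big)\le e^{M^2/2}\,\Q\big((\bW_1,\bW_L)\in E\big)^{1/2}+2L_0^{-1/2}+\varepsilon+o(1),
\end{equation}
uniformly over Borel sets $E\subset\R^{2n}\times\R^{2n}$.
\item Suppose in addition that
\begin{equation}\label{e3.4}
\int_{1/l}^lq^i_t\,dt\to0\quad\text{in probability, for }i=1,2\text{ and every }l\ge1 .
\end{equation}
Then \eqref{e3.3} holds for all $M>0$ and $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We write the remainder in \eqref{e3.2} as the integral of a drift. Fix $i$ and omit it. For $a\in\{1,L\}$ and $a\le t<T_a$, let $\vartheta^a_t=\int_a^t(T_a-s)^{-1}dZ_s$, as in Lemma \ref{leA.1}. If $T_1\ge L$, set $\theta\equiv0$. Otherwise set
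\[
\theta_t=\begin{dcases}
\frac{z+Z_1}{T_1-1}+\vartheta^1_t&\text{for }1\le t<T_1,\\
\frac{Z_L-Z_{T_1}}{T_L-L}+\vartheta^L_t&\text{for }L\le t<T_L,
\end{dcases}
\]
and $\theta_t=0$ for all other $t$. Suppose that $T_1<L$, $T_L\le m$, $\theta\in L^2(0,\infty)$ and \eqref{e3.2} holds. Since $\tilde\beta_{T_a}=0$, identity \eqref{eA.1} gives
\begin{equation}\label{e3.5}
X_{T_a}=\tilde W_{T_a}+\int_0^{T_a}\theta_t\,dt\quad\text{for }a\in\{1,L\}.
\end{equation}

\textbf{Step 2.} We estimate $\theta$. With $N_a$ and $R_a$ as in Lemma \ref{leA.1}, applied to \eqref{e3.1},
\begin{equation}\label{e3.6}
\|\theta\|_{L^2}\le\frac{|z|}{\sqrt{T_1-1}}+\sum_{a\in\{1,L\}}\Big(1+\frac2{\sqrt{T_a/a-1}}\Big)R_a .
\end{equation}
Let $Y_a=\int_0^\infty w(t/a)\,m\cE_t\,dt$. Its $\PP$-expectation is at most $2K_1$. For $t\le T_a$ we have $(t/a)^{1/3}\le(T_a/a)\,w(t/a)$, and therefore
\begin{equation}\label{e3.7}
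N_a\le\Big(\frac{2T_a}aY_a\Big)^{1/2}+\frac5{\sqrt m}\,\frac{T_a}aY_a .
\end{equation}
Thus $N_a$ is bounded in probability, with bounds that depend only on $K$ up to an error $o(1)$. By Lemma \ref{leA.1},
\begin{equation}\label{e3.8}
\Q(R_a>r)\le\Q(N_a>\kappa)+C\kappa/r\quad\text{for all }r,\kappa>0 .
\end{equation}
It follows from \eqref{e3.6} that there is $M=M(K,\varepsilon)$ with
\begin{equation}\label{e3.9}
\Q\big(\|\theta^1\|_{L^2}^2+\|\theta^2\|_{L^2}^2\ge M^2\big)\le\varepsilon+o(1).
\end{equation}

Now assume \eqref{e3.4}. For every $l\ge1$,
\[
\int_0^{T_a}(t/a)^{1/3}q_t\,dt\le2l^{-1/12}Y_a+(T_a/a)^{1/3}\int_{a/l}^{T_a}q_t\,dt .
\]
Letting $m\to\infty$ and then $l\to\infty$, we see that the left side tends to $0$ in probability. So does the last term of \eqref{e3.7}. Hence $N_a\to0$, and $R_a\to0$ by \eqref{e3.8}. In this case \eqref{e3.9} holds for all $M>0$ and $\varepsilon>0$.

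\textbf{Step 3.} We change the measure. The process $\tilde W=(\tilde W^1,\tilde W^2)$ is still a $\Q$-Brownian motion in the filtration $\cF_t\vee\sigma(\tilde\beta^1,\tilde\beta^2)$, in which the whole paths of $\tilde\beta^1$ and $\tilde\beta^2$ are known at time $0$. The drift $(\theta^1,\theta^2)$ is adapted to this filtration. Let $\bar\theta$ be this drift, switched off once its $L^2$ norm reaches $M$. Put
\[
\hat W_t=\tilde W_t+\int_0^t\bar\theta_s\,ds\quad\text{and}\quad
\frac{d\hat\Q}{d\Q}=\exp\Big(-\int_0^\infty\bar\theta\cdot d\tilde W-\frac12\int_0^\infty|\bar\theta|^2dt\Big).
\]
By Girsanov's theorem, $(\hat W,\tilde\beta^1,\tilde\beta^2)$ has the same law under $\hat\Q$ as $(\tilde W,\tilde\beta^1,\tilde\beta^2)$ under $\Q$. The second moment of $d\Q/d\hat\Q$ under $\hat\Q$ is at most $e^{M^2}$. Define $\hat\bW_a$ like $\bW_a$, with $\hat W$ in place of $\tilde W$. By the Cauchy--Schwarz inequality,
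\[
\Q\big((\hat\bW_1,\hat\bW_L)\in E\big)\le e^{M^2/2}\,\Q\big((\bW_1,\bW_L)\in E\big)^{1/2}.
\]
By \eqref{e3.5} and \eqref{e3.9}, $(\bX_1,\bX_L)=(\hat\bW_1,\hat\bW_L)$ outside an event of $\Q$-probability at most $2L_0^{-1/2}+\varepsilon+o(1)$. This proves both assertions.
\end{proof}

\section{Liouville theorem when \texorpdfstring{$p\gg2$}{p>>2}}\label{S4}
We keep the setting of Section \ref{S3} and set $v=0$ on $\{Du=0\}$. The vector $V^i_1$ lies on a sphere of radius $\sqrt m\to\infty$ and of unknown dimension. We first show that it is nevertheless confined to a bounded number of balls of bounded radius.

\begin{lemma}\label{le4.1}
Let $i\in\{1,2\}$ and $\varepsilon\in(0,1)$. There are $N$ and $R$, depending only on $K$ and $\varepsilon$, and for each $m$ a union $\mathcal U$ of at most $N$ balls of radius $R$, such that
\[
\PP(V^i_1\notin\mathcal U)\le3\varepsilon+o(1).
\]
\end{lemma}

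\begin{proof}
We omit the index $i$. Let $M=M(K,\varepsilon)$ be as in Lemma \ref{le3.2}. Since $M$ does not depend on $L_0$, we can choose $\eta\in(0,1)$ small and $L_0$ large so that
\begin{equation}\label{e4.1}
e^{M^2/2}\big(e(\eta+5L_0^{-1/4})\big)^{1/2}+2L_0^{-1/2}\le\varepsilon .
\end{equation}
Let $L\in[L_0,L_0^2]$ be as in Lemma \ref{le2.4}. The time $T_L$ is bounded in probability. Hence by \eqref{e2.7} there is $r=r(K,\varepsilon)$ with
\begin{equation}\label{e4.2}
\Q\Big(\sup_{1\le t\le T_L}|V_t-V_1|>r/2\Big)\le\varepsilon+o(1).
\end{equation}

The kernel $\Gamma(z,z')=e^{-|z-z'|^2/r^2}$ is positive definite. Thus $\Gamma(z,z')=\langle\Psi(z),\Psi(z')\rangle$ for a continuous map $\Psi$ into the unit sphere of a separable Hilbert space. Write $\xi_a=v(\tilde W_{T_a})$, let $\pi$ be the $\Q$-law of $\xi_L$, and put
\[
H=\Big\{z\in\R^n:\int\Gamma(z,z')\,d\pi(z')\ge\eta\Big\}.
\]
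We apply Lemma \ref{leA.2} with $F=\mathbf 1_{\{v\notin H\}}\Psi(v)$ and $G=\Psi(v)$, evaluated at the $i$-th point of the pair. It gives
\[
\E_\Q\big[\mathbf 1_{\{\xi_1\notin H\}}\Gamma(\xi_1,\xi_L)\big]\le\eta+5L_0^{-1/4},
\]
so that
\[
\Q\big(\xi_1\notin H,\ |\xi_1-\xi_L|\le r\big)\le e(\eta+5L_0^{-1/4}).
\]
By \eqref{e3.3} and \eqref{e4.1},
\[
\Q\big(V_{T_1}\notin H,\ |V_{T_1}-V_{T_L}|\le r\big)\le2\varepsilon+o(1).
\]
Together with \eqref{e4.2}, this gives $\PP(\dist(V_1,H)>r/2)\le3\varepsilon+o(1)$.

It remains to cover $H$. Let $r'=r\sqrt{\log(2/\eta)}$. Every open ball of radius $r'$ centered in $H$ has $\pi$-measure at least $\eta/2$. Hence a maximal $2r'$-separated subset of $H$ has at most $N=2/\eta$ points. The balls of radius $R=2r'+r$ about these points have the required property.
\end{proof}

\begin{lemma}\label{le4.2}
Condition \eqref{e3.4} holds.
\end{lemma}

\begin{proof}
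Fix $i$, $l$ and $\varepsilon$, and omit the index $i$. Among the balls of Lemma \ref{le4.1}, keep only those that contain $V_1$ with $\PP$-probability at least $\varepsilon/N$. By \eqref{e2.7} there is $R'=R'(K,\varepsilon,l)$ such that the event
\[
O=\Big\{\sup_{1/l\le t\le l}|V_t-V_1|\le R'\Big\}
\]
has probability at least $1-\varepsilon/(2N)$. Let $O'$ be the event that $O$ occurs and $V_1$ lies in one of the balls kept. Then $\PP(O')\ge1-5\varepsilon-o(1)$.

If $z_0$ is the center of a ball that was kept, then $\PP(|V_t-z_0|\le R+R')\ge\varepsilon/(2N)$ for all $t\in[1/l,l]$. Consequently, on $O'$,
\[
\Theta_t(V_t)\ge c\coloneqq\frac\varepsilon{2N}(1+2R+2R')^{-3}\quad\text{for all }t\in[1/l,l].
\]
The constant $c$ does not depend on $m$. By \eqref{e2.6},
\[
\E\Big[\mathbf 1_{O'}\int_{1/l}^lq_t\,dt\Big]\le\frac{K_1l^{1/4}}{c\sqrt m}\to0 .
\]
Since $\varepsilon$ is arbitrary, \eqref{e3.4} follows.
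\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.3}]
We derive a contradiction from the assumption made at the beginning of Section \ref{S3}. Write $\nu^i_t=\nu(X^i_t)$. We claim that for every $l\ge1$,
\begin{equation}\label{e4.3}
\sup_{1\le t\le l}\frac{|\nu^i_t-\nu^i_1|}{\delta_1}\to0\quad\text{in probability}.
\end{equation}
Let $\tau=l\wedge\inf\{t\ge1:\delta_t=2\delta_1\}$. By \eqref{e2.3} and \eqref{e2.4}, on $[1,\tau]$ the process $\nu^i_t/\delta_1$ has quadratic variation at most $2\int_1^l\cE_t\,dt$ and total drift at most $3\int_1^l\cE_t\,dt$. Both tend to $0$ in mean by \eqref{e2.6}. This proves \eqref{e4.3} with $\tau$ in place of $l$, for $i=1,2$. In particular $\delta_\tau/\delta_1\to1$ in probability. Hence $\PP(\tau=l)\to1$, and the claim follows.

Define
\[
U(x^1,x^2)=\frac{\nu(x^1)-\nu(x^2)}{|\nu(x^1)-\nu(x^2)|}\quad\text{in }\mathcal D,\qquad U=0\quad\text{in }\R^{2n}\setminus\mathcal D .
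\]
Take $L_0=10^8$ and let $L$ be as in Lemma \ref{le2.4}. The times $T^i_1$ and $T^i_L$ are bounded in probability. By \eqref{e4.3}, both $U(\bX_1)$ and $U(\bX_L)$ differ from the unit vector $(\nu^1_1-\nu^2_1)/\delta_1$ by a quantity that tends to $0$ in probability. Therefore
\[
\Q\big(U(\bX_1)\cdot U(\bX_L)\ge1/2\big)\to1 .
\]
By Lemma \ref{le4.2}, we may use \eqref{e3.3} with arbitrarily small $M$ and $\varepsilon$. This gives
\[
\liminf_{m\to\infty}\Q\big(U(\bW_1)\cdot U(\bW_L)\ge1/2\big)\ge(1-2L_0^{-1/2})^2\ge1-4L_0^{-1/2},
\]
and hence
\[
\liminf_{m\to\infty}\E_\Q\big[U(\bW_1)\cdot U(\bW_L)\big]\ge\frac12-6L_0^{-1/2}>\frac14 .
\]
On the other hand, $U$ is antisymmetric, and the two components of $\bW_1$ are independent and identically distributed under $\Q$. Thus $\E_\Q U(\bW_1)=0$. Lemma \ref{leA.2} then bounds the same expectation by $5L_0^{-1/4}=1/20$, a contradiction.
\end{proof}

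\section{Liouville theorem when \texorpdfstring{$p-2\ll1$}{p-2<<1}}\label{S5}
In this section $\gamma$ is the standard Gaussian measure on $\R^n$. The norms $\|\cdot\|_r$ and the inner product $\langle\cdot,\cdot\rangle$ are taken with respect to $\gamma$. We write $c_0=10^{-4}$.

\begin{lemma}\label{le5.1}
For a symmetric matrix $H$, let $P_H(y)=Hy\cdot y-\tr H$. Then $\|P_H\|_2=\sqrt2\,|H|$ and $\|P_H\|_1\le(1-c_0)\|P_H\|_2$.
\end{lemma}

\begin{proof}
After diagonalizing $H$, one finds that $P_H$ has mean $0$, variance $2|H|^2$ and fourth cumulant $48\tr H^4\ge0$. For $H\ne0$, the function $Y=|P_H|/\|P_H\|_2$ therefore satisfies $\|Y\|_4^4\ge3$. By hypercontractivity \cite[Theorem 5.10]{Jan}, $\|Y\|_r\le r-1$ for $r\ge2$. Hence
\[
2\le\int(Y^3+Y^2)(Y-1)\,d\gamma\le(5^3+3^2)\|Y-1\|_2=134\sqrt{2-2\|Y\|_1},
\]
which gives $\|Y\|_1\le1-c_0$.
\end{proof}

\begin{lemma}\label{le5.2}
Suppose that $m=p-2\le1/5$ and $0<\alpha<1-(1-c_0)m-9m^2$. Then $(p,\alpha)$ is a Liouville pair.
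\end{lemma}

\begin{proof}
Let $u$ be a non-affine entire $p$-harmonic function satisfying \eqref{e1.3}. Since $p<3$, we have $u\in W^{2,2}_{\mathrm{loc}}$ and
\[
\|D^2u\|_{L^2(B_r)}\le C(n,p)\,r^{-1}\|Du\|_{L^2(B_{2r})};
\]
see \cite{MW,DPZZ}. In particular, the Gaussian integrals below are finite and locally bounded in $s$.

Let $U(y)=e^{-2s}u(e^sy)$ and let $U=\sum_jU_j$ be its Hermite expansion. We have $\Delta U=-m\,D^2U\nu\cdot\nu$ almost everywhere, for a measurable unit vector field $\nu$. Consider the variance of $DU$, namely
\[
\Phi(s)=\sum_{j\ge2}j\|U_j\|_2^2>0 .
\]
Since $\partial_sU=(y\cdot D-\Delta-2)U+\Delta U$ and $(y\cdot D-\Delta)U_j=jU_j$,
\begin{equation}\label{e5.1}
\frac12\Phi'=\sum_{j\ge3}j(j-2)\|U_j\|_2^2+\sum_{j\ge2}j\langle U_j,\Delta U\rangle\quad\text{for almost every }s .
\end{equation}
Termwise differentiation is justified because both series are dominated by $C\|D^2U\|_2^2$.

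Put $H=\int D^2U\,d\gamma$ and $R=\|D^2U-H\|_2$. Then
\[
2U_2=P_H,\quad |H|^2\le\Phi\quad\text{and}\quad R^2=\sum_{j\ge3}j(j-1)\|U_j\|_2^2 .
\]
The first sum in \eqref{e5.1} is at least $R^2/2$, and
\[
\Big|\sum_{j\ge3}j\langle U_j,\Delta U\rangle\Big|\le\sqrt{3/2}\;mR\,(|H|+R).
\]
The function $H\nu\cdot\nu$ differs from the midpoint of the spectrum of $H$ by at most $|H|/\sqrt2$, and $P_H$ has mean zero. Thus Lemma \ref{le5.1} gives
\[
|\langle P_H,\Delta U\rangle|\le m\Big(\frac{|H|}{\sqrt2}\|P_H\|_1+R\|P_H\|_2\Big)\le m(1-c_0)|H|^2+\sqrt2\,m|H|R .
\]
Combining these estimates and using $m\le1/5$, we obtain
\[
\frac12\Phi'\ge\frac14R^2-3m|H|R-m(1-c_0)|H|^2\ge-\big((1-c_0)m+9m^2\big)\Phi .
\]
But \eqref{e1.3} implies $\Phi(s)\le C_ue^{2(\alpha-1)s}$ for $s\ge0$. Letting $s\to\infty$, we contradict the assumption on $\alpha$.
\end{proof}

\section{Interior and global \texorpdfstring{$C^{1,\alpha}$}{C1,a} regularity}\label{S6}
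Throughout this section, $(p,\alpha')$ is a Liouville pair and $0<\alpha<\min\{\alpha',1\}$. Constants may now depend on $n$ and $p$.

\begin{lemma}\label{le6.1}
Let $u\in C^1(\{x_n\ge0\})$ be $p$-harmonic in $\{x_n>0\}$ and affine on $\{x_n=0\}$. If $|Du|\le C(1+|x|)^\alpha$, then $u$ is affine.
\end{lemma}

\begin{proof}
Let $M(r)=\sup_{B_r^+}|Du|$. By the boundary H\"older gradient estimate (\cite{Lie}, or \cite{LLYZ2} applied to stationary solutions) and scaling, there is $\bar\alpha=\bar\alpha(n,p)>0$ such that
\begin{equation}\label{e6.1}
[Du]_{C^{\bar\alpha}(B_r^+)}\le Cr^{-\bar\alpha}M(2r)\quad\text{for all }r>0 .
\end{equation}
If $M$ is bounded, we conclude by letting $r\to\infty$.

Suppose that $M$ is unbounded. Since $r^{-\alpha'}M(r)\to0$, there are $r_j\to\infty$ such that $M(r)\le(r/r_j)^{\alpha'}M(r_j)$ for all $r\ge r_j$. By \eqref{e6.1}, a subsequence of
\[
\frac{u(r_jx)-u(0)}{r_jM(r_j)}
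\]
converges in $C^1_{\mathrm{loc}}(\{x_n\ge0\})$ to a $p$-harmonic function $\bar u$. It satisfies
\[
\bar u=0\ \text{ on }\{x_n=0\},\quad D\bar u(0)=0,\quad\sup_{B_1^+}|D\bar u|=1\quad\text{and}\quad|D\bar u|\le(1+|x|)^{\alpha'}.
\]
The odd extension of $\bar u$ is entire, $p$-harmonic and not affine. This contradicts the fact that $(p,\alpha')$ is a Liouville pair.
\end{proof}

Let $\Omega$ be a bounded smooth domain. Write $d_x=\dist(x,\partial\Omega)$ and $d_{x,y}=\min\{d_x,d_y\}$. For $\varepsilon>0$, consider the regularized problem
\begin{equation}\label{e6.2}
\left\{\begin{aligned}
-\dv\big((\varepsilon^2+|Du|^2)^{\frac{p-2}2}Du\big)&=f&&\text{in }\Omega\\
u&=g&&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{le6.2}
Let $u\in C^\infty(\overline\Omega)$ solve \eqref{e6.2}. Suppose that $\alpha=1/(p-1)$ or $f\equiv0$. Then
\begin{align}
\sup_{x\ne y}\,d_{x,y}^{1+\alpha}\frac{|Du(x)-Du(y)|}{|x-y|^\alpha}&\le C\Big(\|u\|_{L^\infty}+\|f\|_{L^\infty}^{\frac1{p-1}}\Big),\label{e6.3}\\
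[Du]_{C^\alpha(\overline\Omega)}&\le C\Big(\|u\|_{L^\infty}+\|f\|_{L^\infty}^{\frac1{p-1}}+\|g\|_{C^{1,\alpha}(\overline\Omega)}\Big),\label{e6.4}
\end{align}
where $C$ depends only on $n$, $p$, $\alpha$ and $\Omega$.
\end{lemma}

\begin{proof}
Suppose that one of the estimates fails. The class of problems \eqref{e6.2} is invariant under multiplication of $u$ by positive constants. Hence there are $u_j$, $f_j$, $g_j$, $\varepsilon_j$ for which the left side equals $1$ and the bracket on the right tends to $0$.

Choose $x_j\ne y_j$ at which the quotient on the left is at least $1/2$, and put $r_j=|x_j-y_j|$. Let $d_j=d_{x_j,y_j}$ in the case of \eqref{e6.3}, and $d_j=1$ in the case of \eqref{e6.4}. By interpolation \cite[Lemmas 6.32 and 6.35]{GT}, we have $\sup d_x|Du_j|\to0$ in the first case and $\sup|Du_j|\to0$ in the second. In both cases it follows that $r_j/d_j\to0$.

Let $\ell_j$ be the first order Taylor polynomial of $u_j$ at $x_j$, and set
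\[
\lambda_j=\frac{r_j^\alpha}{d_j^{1+\alpha}},\quad
\tilde u_j(x)=\frac{(u_j-\ell_j)(x_j+r_jx)}{r_j\lambda_j}\quad\text{and}\quad
a_j=\frac{(Du_j(x_j),\varepsilon_j)}{\lambda_j}\in\R^{n+1}.
\]
On every bounded set, $[D\tilde u_j]_{C^\alpha}\le4$ for large $j$. Also $\tilde u_j(0)=0$, $D\tilde u_j(0)=0$, and $|D\tilde u_j|\ge1/2$ at some unit vector. Along a subsequence, the rescaled domains converge to a set $\Omega_\infty$, which is $\R^n$ or, only in the case of \eqref{e6.4}, a half-space. The functions $\tilde u_j$ converge locally in $C^1$ to a non-affine function $\tilde u$ on $\overline{\Omega_\infty}$ with $|D\tilde u|\le4|x|^\alpha$.

If $\Omega_\infty$ is a half-space, then $\tilde u$ is affine on its boundary. Indeed, $u_j-\ell_j=g_j-\ell_j$ on $\partial\Omega$ and $\|g_j-\ell_j\|_{C^{1,\alpha}(\overline\Omega)}\to0$. Hence the $C^\alpha$ seminorm of the tangential gradient of the boundary values tends to $0$, and the rescaling preserves this seminorm.

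Regard $\tilde u_j$ as a function of $n+1$ variables that is independent of the last one. Then
\[
-\dv\big(|a_j+D\tilde u_j|^{p-2}(a_j+D\tilde u_j)\big)=r_j\lambda_j^{1-p}f_j(x_j+r_jx).
\]
The right side tends to $0$ uniformly, since either $f_j\equiv0$ or $r_j\lambda_j^{1-p}=d_j^p$. After passing to a further subsequence, there are two cases.

\noindent\textbf{Case 1:} $a_j\to a$. Then $\tilde u(x)+a\cdot(x,x_{n+1})$ is $p$-harmonic in $\Omega_\infty\times\R$. It is affine by the Liouville property in dimension $n+1$ or by Lemma \ref{le6.1}. This is a contradiction.

\noindent\textbf{Case 2:} $|a_j|\to\infty$ and $a_j/|a_j|\to(b,b_{n+1})$. Subtract $|a_j|^{p-2}a_j$ inside the divergence and divide by $|a_j|^{p-2}$. In the limit,
\[
\Delta\tilde u+(p-2)D^2\tilde u\,b\cdot b=0\quad\text{in }\Omega_\infty .
\]
After a linear change of variables, $\tilde u$ is harmonic with subquadratic growth. In the half-space case, we subtract an affine function and reflect oddly. The classical Liouville theorem shows that $\tilde u$ is affine, which is again a contradiction.
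\end{proof}

\begin{proof}[Proof of Theorems \ref{th1.1} and \ref{th1.2}]
Let $p_0=\max\{p(2),4\}$, with $p(2)$ from Theorem \ref{th1.3}, and let $p_1=2+c_0/20$. For $0<m\le c_0/20$,
\[
\frac1{1+m}\le1-m+m^2<1-(1-c_0)m-9m^2 .
\]
Hence, by Theorem \ref{th1.3} and Lemma \ref{le5.2}, every $p$ in \eqref{e1.2} belongs to a Liouville pair $(p,\alpha')$ with $\alpha'>1/(p-1)$. Thus Lemma \ref{le6.2} applies with $\alpha=1/(p-1)$.

For Theorem \ref{th1.2}, extend and mollify $f$ and $g$, and let $u^\varepsilon$ solve \eqref{e6.2} with the mollified data $f^\varepsilon$ and $g^\varepsilon$. By the classical theory \cite{LU}, $u^\varepsilon\in C^\infty(\overline\Omega)$. Comparison with functions of the form $\pm(c_1-c_2e^{x_1})$ gives
\[
\|u^\varepsilon\|_{L^\infty}\le\|g^\varepsilon\|_{L^\infty}+C\|f^\varepsilon\|_{L^\infty}^{1/(p-1)} .
\]
As $\varepsilon\to0$, the functions $u^\varepsilon$ converge weakly in $W^{1,p}(\Omega)$ to the unique minimizer of the limiting energy, which is $u$. The theorem follows from \eqref{e6.4} and interpolation.

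For Theorem \ref{th1.1}, argue in the same way in $\Omega=B_{3/4}$, with $g^\varepsilon$ a mollification of $u$, and use \eqref{e6.3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co1.2}]
Let $K\ge1$ and $p\ge\max\{p(K+1),K+2\}$. Then Lemma \ref{le6.2} applies with $f\equiv0$ and $\alpha=K/(p-1)$. By the approximation above, $\alpha(n,p)\ge K/(p-1)$ for every $n$.
\end{proof}

\appendix
\section{Two lemmas on Brownian motion}\label{SA}
Let $(W,\beta)$ be a standard $(\cF_t)$-Brownian motion in $\R^n\times\R$. For $a>0$, let $T_a=\inf\{t\ge a:\beta_t=0\}$.

\begin{lemma}\label{leA.1}
Let $dV=\Sigma\,dW+\sigma\,d\beta+k\,dt$ be an It\^o process in $\R^n$ and let $q=|\Sigma|^2+|\sigma|^2$. Put
\[
Z_t=-\int_0^t\beta_s\,dV_s\quad\text{and}\quad\vartheta^a_t=\int_a^t\frac{dZ_s}{T_a-s}\quad\text{for }a\le t<T_a,
\]
where the last integral is defined pathwise by integration by parts. Let
\begin{align*}
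N_a&=\Big(\int_0^{T_a}(t/a)^{1/3}q_t\,dt\Big)^{1/2}+\int_0^{T_a}(t/a)^{1/3}|k_t|\,dt,\\
R_a&=a^{-1/2}\sup_{t\le a}|Z_t|+\|\vartheta^a\|_{L^2(a,T_a)} .
\end{align*}
Then $\E[R_a\mathbf 1_{\{N_a\le\kappa\}}]\le C\kappa$ for all $\kappa>0$, with an absolute constant $C$. Moreover, on $\{R_a<\infty\}$,
\begin{equation}\label{eA.1}
\int_a^{T_a}\vartheta^a_t\,dt=Z_{T_a}-Z_a .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $a=1$. Write $T=T_1$ and $\vartheta=\vartheta^1$. For $t<T$,
\[
\int_1^t\vartheta_s\,ds=Z_t-Z_1-(T-t)\vartheta_t .
\]
If $\vartheta\in L^2(1,T)$, the last term tends to $0$ along some sequence $t\uparrow T$. This gives \eqref{eA.1}.

Stop $V$ when the running version of $N_1$ first exceeds $\kappa$. On $\{N_1\le\kappa\}$ this changes nothing before time $T$, so we may assume that $N_1\le\kappa$ always. The random variable $\sup_{t\le1}t^{-1/3}|\beta_t|$ is square integrable. Hence Doob's inequality gives $\E\sup_{t\le1}|Z_t|\le C\kappa$.

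For $t\ge1$, on $\{t<T\}$, the conditional density of $T-t$ given $\cF_t$ is $\psi(\beta_t,\cdot)$, where
\[
\psi(x,r)=|x|(2\pi r^3)^{-1/2}e^{-x^2/(2r)} .
\]
We use two consequences. First, given $\cF_t$, the variable $G_t=|\beta_t|/\sqrt{T-t}$ is distributed on $\{t<T\}$ as the modulus of a standard Gaussian. Second, by the formula for initial enlargement of filtrations \cite{Jac}, on $[1,T)$ we have
\[
d\beta_t=d\hat\beta_t+\partial_x\log\psi(\beta_t,T-t)\,dt=d\hat\beta_t+\frac{1-G_t^2}{\beta_t}\,dt,
\]
where $(W,\hat\beta)$ is a Brownian motion up to time $T$ in the filtration $\cF_t\vee\sigma(T)$. Therefore $-\vartheta=\vartheta'+\vartheta''+\vartheta'''$, where
\[
\vartheta'_t=\int_1^t\frac{\beta_s(\Sigma_s\,dW_s+\sigma_s\,d\hat\beta_s)}{T-s},\quad
\vartheta''_t=\int_1^t\frac{(1-G_s^2)\sigma_s}{T-s}\,ds,\quad
\vartheta'''_t=\int_1^t\frac{\beta_sk_s}{T-s}\,ds .
\]
We estimate these terms in $L^2(1,T)$ by It\^o's isometry, Hardy's inequality and Minkowski's inequality, respectively. In each case we then condition on $\cF_s$. This gives
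\begin{align*}
\E\|\vartheta'\|_{L^2}^2&\le\E\int_1^TG_s^2q_s\,ds=\E\int_1^Tq_s\,ds\le\kappa^2,\\
\E\|\vartheta''\|_{L^2}^2&\le4\,\E\int_1^T(1-G_s^2)^2q_s\,ds=8\,\E\int_1^Tq_s\,ds\le8\kappa^2,\\
\E\|\vartheta'''\|_{L^2}&\le\E\int_1^TG_s|k_s|\,ds\le\E\int_1^T|k_s|\,ds\le\kappa .
\end{align*}
Hence $\E\|\vartheta\|_{L^2}\le5\kappa$.
\end{proof}

Now let $(W^1,\beta^1)$ and $(W^2,\beta^2)$ be independent copies of $(W,\beta)$. Let $T^i_a$ be the corresponding times, and put $\bW_a=(W^1_{T^1_a},W^2_{T^2_a})$.

\begin{lemma}\label{leA.2}
Let $F$ and $G$ be Borel maps from $\R^{2n}$ to the closed unit ball of a separable Hilbert space. Then for all $L\ge1$,
\[
\big|\E\langle F(\bW_1),G(\bW_L)\rangle-\langle\E F(\bW_1),\E G(\bW_L)\rangle\big|\le5L^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf B=(W^1,\beta^1,W^2,\beta^2)$, with natural filtration $(\mathcal B_t)$, and let $s=\sqrt L$. The centered variable $G'=G(\bW_L)-\E G(\bW_L)$ depends only on $(\mathsf B_t)_{t\ge L}$. By the Markov property, $\E[G'\mid\mathcal B_L]$ is a function of $\mathsf B_L$ with mean zero and $L^2$ norm at most $1$. Conditioning further on $\mathcal B_s$ multiplies the norm of its $j$-th Hermite component by $(s/L)^{j/2}$. Hence
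\[
\big\|\E[G'\mid\mathcal B_s]\big\|_{L^2}\le(s/L)^{1/2}=L^{-1/4}.
\]
Let $O=\{\max_iT^i_1\le s\}$. Then $\mathbf 1_OF(\bW_1)$ is $\mathcal B_s$-measurable, so that $|\E\langle\mathbf 1_OF(\bW_1),G'\rangle|\le L^{-1/4}$. The complement of $O$ has probability at most $2L^{-1/4}$ by the arcsine law, and $|G'|\le2$. Its contribution is therefore at most $4L^{-1/4}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ATU1} D.~J. Ara\'ujo, E.~V. Teixeira and J.~M. Urbano. A proof of the $C^{p'}$-regularity conjecture in the plane. \emph{Adv. Math.}, 316:541--553, 2017.
\bibitem{ATU2} D.~J. Ara\'ujo, E.~V. Teixeira and J.~M. Urbano. Towards the $C^{p'}$-regularity conjecture in higher dimensions. \emph{Int. Math. Res. Not.}, (20):6481--6495, 2018.
\bibitem{DiB} E. DiBenedetto. $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations. \emph{Nonlinear Anal.}, 7:827--850, 1983.
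\bibitem{DF} E. DiBenedetto and A. Friedman. H\"older estimates for nonlinear degenerate parabolic systems. \emph{J. Reine Angew. Math.}, 357:1--22, 1985.
\bibitem{DPZZ} H. Dong, F. Peng, Y.~R.-Y. Zhang and Y. Zhou. Hessian estimates for equations involving $p$-Laplacian via a fundamental inequality. \emph{Adv. Math.}, 370:107212, 2020.
\bibitem{ES} L.~C. Evans and C.~K. Smart. Adjoint methods for the infinity Laplacian partial differential equation. \emph{Arch. Ration. Mech. Anal.}, 201:87--113, 2011.
\bibitem{Fol} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic differential systems}, Lect. Notes Control Inf. Sci. 69, pages 156--163. Springer, 1985.
\bibitem{GT} D. Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.
\bibitem{IJS} C. Imbert, T. Jin and L. Silvestre. H\"older gradient estimates for a class of singular or degenerate parabolic equations. \emph{Adv. Nonlinear Anal.}, 8:845--867, 2019.
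\bibitem{IM} T. Iwaniec and J.~J. Manfredi. Regularity of $p$-harmonic functions on the plane. \emph{Rev. Mat. Iberoamericana}, 5:1--19, 1989.
\bibitem{Jac} J. Jacod. Grossissement initial, hypoth\`ese (H$'$) et th\'eor\`eme de Girsanov. In \emph{Grossissements de filtrations: exemples et applications}, Lecture Notes in Math. 1118, pages 15--35. Springer, 1985.
\bibitem{Jan} S. Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.
\bibitem{LU} O.~A. Ladyzhenskaya and N.~N. Ural'tseva. \emph{Linear and quasilinear elliptic equations}. Academic Press, 1968.
\bibitem{LL} S.-C. Lee and T. Lee. The $C^{p'}$-regularity conjecture near $p=2$. arXiv:2609.09966, 2026.
\bibitem{LLYZ1} S.-C. Lee, Y. Lian, H. Yun and K. Zhang. Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity. arXiv:2503.04384, 2025.
\bibitem{LLYZ2} S.-C. Lee, Y. Lian, H. Yun and K. Zhang. Boundary H\"older gradient estimates for parabolic $p$-Laplace type equations. arXiv preprint, June 2025.
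\bibitem{Lie} G.~M. Lieberman. Boundary regularity for solutions of degenerate elliptic equations. \emph{Nonlinear Anal.}, 12:1203--1219, 1988.
\bibitem{MWZ} D. Ma, P. Wang and H. Zhu. The $C^{p'}$-regularity conjecture at large exponents. arXiv:2612.05326, 2026.
\bibitem{MW} J.~J. Manfredi and A. Weitsman. On the Fatou theorem for $p$-harmonic functions. \emph{Comm. Partial Differential Equations}, 13:651--668, 1988.
\bibitem{Oh} J. Oh. Optimal gradient regularity and the $C^{p'}$-regularity conjecture under axial symmetry. arXiv:2612.09332, 2026.
\bibitem{OAI} OpenAI. Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions. Preprint, github.com/openai/math, 2026.
\bibitem{Sim} L. Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations}, 5:391--407, 1997.
\bibitem{Tol} P. Tolksdorf. Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations}, 51:126--150, 1984.
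\bibitem{Uhl} K. Uhlenbeck. Regularity for a class of non-linear elliptic systems. \emph{Acta Math.}, 138:219--240, 1977.
\bibitem{Ura} N.~N. Ural'tseva. Degenerate quasilinear elliptic systems. \emph{Zap. Nau\v{c}n. Sem. LOMI}, 7:184--222, 1968.
\end{thebibliography}

\end{document}
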